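\documentclass[10pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{Def}[theorem]{Definition}

\newcommand{\QED}{\ \rule{.1in}{.1in}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\OPT}{\mathop{\rm OPT}}

\begin{document}

\Large
\begin{center}
{\bf Fully polynomial formulations for knapsack sets, and bounded pitch inequalities for general covering sets}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\normalsize

\begin{abstract}
We show that $m$ covering constraints in $n$ binary variables, with arbitrary nonnegative coefficients, have a linear relaxation of size $(m\,n^{O(1)})^\pi$ that satisfies every valid inequality of pitch $\le \pi$. We then show that every minimum or maximum knapsack set has a linear relaxation of size polynomial in $n$ and $1/\epsilon$ whose integrality gap is at most $1+\epsilon$. This relaxation is independent of the objective function and can be written down in polynomial time, which answers a question of Van Vyve and Wolsey. For minimum knapsack, the best previous relaxation had quasi-polynomial size and gap $2+\epsilon$. Both results rest on a hashing scheme whose error bound can be derived inside a small linear program.
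\end{abstract}

\section{Introduction}

We begin with covering sets. For $A \in \Z_+^{m\times n}$ and $b \in \Z_+^m$, let
\begin{align}
& \Sigma(A,b) \ \doteq \ \{\, x \in \{0,1\}^n \, : \, Ax \ge b \,\}. \label{cover}
\end{align}
Throughout, $n \ge 2$ and this set is nonempty. Set covering is the case where $A$ is a $0/1$ matrix and $b$ is the all-ones vector. An \textit{extended formulation} is a linear system in $x$ and additional variables whose projection to $x$-space contains \eqref{cover}. Its \textit{size} is the number of variables and constraints, and it \textit{satisfies} an inequality if every point of the projection does. Our formulations never depend on an objective function.

\begin{Def} \cite{BZ04}. Let $\alpha \ge 0$ have support $S(\alpha)$, and let $\pi \ge 0$ be an integer. The inequality $\alpha^T x \ge \alpha_0$ has {\bf pitch} $\le \pi$ if the $\min\{\pi, |S(\alpha)|\}$ smallest positive entries of $\alpha$ add up to $\alpha_0$ or more.
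\end{Def}
In particular, a valid inequality whose coefficients and right-hand side lie in $\{0,1,\ldots,p\}$ has pitch $\le p$. For set covering the following is known.

\begin{theorem}\label{known1} \cite{BZ18,FHW} For each $\pi \ge 1$, a set covering problem has an extended formulation of size $(mn)^{O(\pi)}$ that satisfies all valid inequalities of pitch $\le \pi$.
\end{theorem}

Polynomial size for fixed $\pi$ was first achieved in \cite{BZ04}; see also \cite{Mas}. Bienstock and Zuckerberg \cite{BZ18} raise the question of an analogue for a knapsack constraint. The closest result is due to Fiorini, Huynh and Weltge \cite{FHW}, who obtain size $(m\, n^{O(\log n)})^\pi$ for general $A$ by using the monotone circuits of \cite{BW}. Our first result makes this bound polynomial.

\begin{theorem}\label{pitch} There is an absolute constant $C$ such that, for all $A$, $b$ and $\pi \ge 1$, the set $\Sigma(A,b)$ has an extended formulation of size at most $(m\,n^C)^\pi$ that satisfies all valid inequalities of pitch $\le \pi$. It can be constructed in time polynomial in this bound and the input length.
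\end{theorem}

Our second and main result concerns the case $m=1$, the \textit{minimum-knapsack set}
\begin{align}
& \Pi \ \doteq \ \Big\{\, x \in \{0,1\}^n \, : \, \sum_{j=1}^n w_j x_j \ge w_0 \,\Big\}, \label{knap}
\end{align}
for which we write $\OPT(c) \doteq \min\{c^T x : x \in \Pi\}$. Extending the cases $p \le 2$ treated in \cite{FMMS}, Bienstock and Zuckerberg proved the following (see also \cite{BFMMSZ}).

\begin{theorem}\label{known2} \cite{BZ18} For fixed $p$, the valid inequalities for $\Pi$ with coefficients and right-hand side in $\{0,1,\ldots,p\}$ can be separated, up to additive error $\epsilon$, in time polynomial in $n$ and $1/\epsilon$.
\end{theorem}

The degree of this polynomial grows with $p$, and the theorem gives no compact formulation. Exact formulations of knapsack polytopes can require size $2^{\Omega(\sqrt n)}$ \cite{PV}. Van Vyve and Wolsey \cite{VW} asked whether approximate ones can have size polynomial in $n$ and $1/\epsilon$. To our knowledge the best answers so far are these.

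\begin{theorem}\label{known3} Let $0 < \epsilon < 1$. (a) \cite{Bien} A maximum-knapsack set has an extended formulation of size $n^{O(1/\epsilon)}$ with integrality gap at most $1+\epsilon$. (b) \cite{BFHS} A minimum-knapsack set has one of size $(1/\epsilon)^{O(1)} n^{O(\log n)}$ with integrality gap at most $2+\epsilon$.
\end{theorem}

As noted in \cite{BFHS}, it was open whether size $f(\epsilon)\,n^{O(1)}$ is possible in (a), and whether polynomial size allows any constant gap in (b). The problem is easier if the formulation may depend on the objective \cite{BM}, and additional variables cannot be avoided \cite{FS}. We settle both questions.

\begin{theorem}\label{main} Given a minimum-knapsack set $\Pi$ and $0<\epsilon<1$, one can construct, in time polynomial in the input length and $1/\epsilon$, an extended formulation of size $(n/\epsilon)^{O(1)}$ whose projection $Q$ satisfies $\Pi \subseteq Q \subseteq [0,1]^n$ and
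$$ c^T x \ \ge \ \OPT(c) - \epsilon \, \|c\|_\infty \qquad \text{for all } x \in Q \text{ and all } c \in \R^n. $$
\end{theorem}

\begin{corollary}\label{cor} Let $0<\epsilon<1$.
\begin{itemize}
\item[(a)] Every minimum-knapsack set has an extended formulation of size $(n/\epsilon)^{O(1)}$ with integrality gap at most $1+\epsilon$ for all $c \ge 0$.
\item[(b)] The same is true for every maximum-knapsack set.
\item[(c)] For every $p \ge 1$, the set $\Pi$ has an extended formulation of size $(np/\epsilon)^{O(1)}$ that satisfies, within additive error $\epsilon$, all valid inequalities with coefficients in $[-p,p]$ and arbitrary right-hand side.
\end{itemize}
\end{corollary}

Thus the inequalities in Theorem \ref{known2} can be enforced up to $\epsilon$ with polynomial dependence on $p$. By Theorem \ref{pitch} they can also be enforced exactly in size $n^{O(p)}$. A cut derived from our formulations need not itself have small coefficients, so there is no conflict with the NP-hardness of separating pitch-1 inequalities \cite{FMMS}.

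The dependence on $1/\epsilon$ in Theorem \ref{main} cannot be improved to a polynomial in $\log(1/\epsilon)$ unless P $=$ NP, because $c = w$ and $\epsilon < 1/\|w\|_\infty$ would then decide subset sum. Our exponents are large, and for $0/1$ matrices the constructions of \cite{BZ18,FHW} remain smaller. We do not know whether size $(np)^{O(1)}$ suffices with no error at all when the coefficients in Corollary \ref{cor}(c) are integers.

\begin{remark}\label{FT} Frank and Tardos \cite{FT} compute in polynomial time, from a rational vector $v$ of dimension $r$ and a positive integer $N$, an integral vector $\bar v$ with $\|\bar v\|_\infty \le 2^{4r^3}N^{r(r+2)}$ such that $v^Tz$ and $\bar v^Tz$ have the same sign for all integral $z$ with $\|z\|_1 < N$. Apply this to $(w,w_0)$ with $N = n+2$. Then replace each $w_j$, $j \ge 1$, by $(n+1)w_j+1$, and $w_0$ by $(n+1)w_0$. Neither step changes $\Pi$. Hence we assume $1 \le w_j \le 2^{O(n^3)}$ for $1 \le j \le n$.
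\end{remark}

\section{Equality tests}\label{sectest}

Both constructions must estimate the probability that a long binary string, computed from $x$, equals a string $a$ which is not known when the formulation is written. The classical tool is to compare the values of two polynomials at a random point. However, a small linear program stores only marginal distributions, which need not come from any joint distribution. The error bound must therefore follow from inequalities that each involve very little information. In this section we build a hash function with that property.

\subsection{Local measures}

We use the framework of Sherali and Adams \cite{SA}. A \textit{system} consists of finitely many \textit{symbols}, each with a finite domain, and a list of constraints, each a relation among some of the symbols. For a set $U$ of symbols, $\Omega(U)$ denotes the set of assignments to $U$ that satisfy every constraint whose symbols all lie in $U$.

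\begin{Def} A {\bf signed local measure of order $k$} is a family of real numbers $\mu(U,\xi)$, for $|U| \le k$ and $\xi \in \Omega(U)$, such that
\begin{align}
& \mu(U',\xi') \ = \sum_{\xi \in \Omega(U)\,:\ \xi|_{U'} = \xi'} \mu(U,\xi) \qquad \text{for all } U' \subseteq U,\ \xi' \in \Omega(U'). \label{marg}
\end{align}
It is a {\bf local measure} if all these numbers are nonnegative.
\end{Def}
For fixed $k$, this linear system has size polynomial in the number of symbols and the size of their domains.

Write $[\,\cdot\,]$ for the indicator of a condition. If $f$ is a function of the symbols in $U$, with $|U| \le k$, put $\mu(f) \doteq \sum_{\xi \in \Omega(U)} f(\xi)\mu(U,\xi)$. By \eqref{marg}, enlarging $U$ does not change this value. On a linear combination of such functions, or a product of such combinations, $\mu$ is evaluated by expanding and summing term by term. We use two immediate rules.
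\begin{itemize}
\item[(m.1)] An equation between functions that holds on $\Omega(U)$, for some $U$ with $|U| \le k$, is preserved by $\mu$. For a local measure, so is an inequality.
\item[(m.2)] If $\mu$ is a local measure of order $k$ and $f \ge 0$ is a function of $k'$ symbols, then $g \mapsto \mu(fg)$ is a local measure of order $k-k'$. We denote it by $\mu(f\,\cdot)$.
\end{itemize}

\subsection{The hash function}

We compress a string repeatedly, using polynomials so short that all their coefficients fit in one symbol. One compression can erase a difference between two strings, with a probability too large for our purposes. We therefore keep the uncompressed strings as well, so that a failed step is attempted again with fresh randomness. This is in the spirit of searching with noisy answers \cite{FRPU}.

Fix an integer $L \ge 2$ and $0<\delta \le 1$. Let $d \ge 4$ be the least integer with $(d/2)^d \ge L/\delta$. Put $T = 2d$, and let $\F$ be a field of prime order $q$ with $T^2 \le q \le 2T^2$. Then
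\begin{align}
& 2^T\, T^{-d} \ \le \ \delta/L \qquad \text{and} \qquad q^T \ = \ (L/\delta)^{O(1)}, \label{param}
\end{align}
the latter by the minimality of $d$.

For $\tau \in \F$ and a string $y$ over $\F$, define $R_\tau(y)$ as follows. Cut $y$ into consecutive \textit{blocks} of $T$ entries, padding the last with zeros. Replace each block $B = (y_0,\ldots,y_{T-1})$ by the single entry $B(\tau) \doteq \sum_i y_i\tau^i$. Given $z \in \F^L$ and a \textit{seed} $\sigma \in \F^T$, define strings $Z_{t,i}$, for $0 \le t \le T$ and $i \ge 0$, by
$$ Z_{t,0} = z, \qquad Z_{0,i} = \text{the empty string} \quad (i \ge 1), $$
$$ Z_{t,i} \ = \ Z_{t-1,i} \ \text{ followed by } \ R_{\sigma_t}(Z_{t-1,i-1}) \quad (t,i \ge 1). $$
The hash of $z$ is $h_\sigma(z) \doteq Z_{T,d}$. It is linear in $z$.

\begin{lemma}\label{length} The string $h_\sigma(z)$ has at most $2T$ entries.
\end{lemma}
\noindent {\em Proof.} For $t,i \ge 1$ the lengths satisfy $|Z_{t,i}| \le |Z_{t-1,i}| + |Z_{t-1,i-1}|/T + 1$. Induction on $t$ gives
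$$ |Z_{t,i}| \ \le \ L\,2^t\,T^{-i} + T\big((1+1/T)^t - 1\big). $$
By \eqref{param}, $|Z_{T,d}| \le 1 + (e-1)T \le 2T$. \QED\\

Next we trace one entry of $z$ through this process. Fix $1 \le j \le L$ and a pattern $s \in \{0,1\}^t$, where $0 \le t \le T$. A \textit{pointer} starts at entry $j$ of $Z_{0,0}$. Suppose that after $r-1$ steps it is at an entry of $Z_{r-1,i}$. Let $B_r$ be the block of $Z_{r-1,i}$ containing that entry. Then $f_r \doteq B_r(\sigma_r)$ is an entry of $Z_{r,i+1}$. If $s_r = 1$, the pointer moves to this entry. If $s_r = 0$, it stays at the same entry, now regarded as an entry of $Z_{r,i}$.

The block $B_r$ consists of $T$ linear forms in $z$ that depend only on $j$, on $s_1,\ldots,s_{r-1}$ and on $\sigma_1,\ldots,\sigma_{r-1}$. So for $s \in \{0,1\}^t$ and $\sigma \in \F^t$ we have a linear map
$$ M_{j,s,\sigma}(z) \ \doteq \ (z_j,\ f_1,\ldots,f_t,\ B_{t+1}) $$
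with at most $2T+1$ components.

\begin{Def}\label{reg} A {\bf register} consists of $L$ symbols $u_1,\ldots,u_L$ with domain $\{0,1\} \subseteq \F$, together with the following symbols and constraints. Write $u^{(\ell)} = (u_1,\ldots,u_\ell,0,\ldots,0)$. For each $0 \le \ell \le L$ there is one symbol for each vector $h_\sigma(u^{(\ell)})$ and one for each vector $M_{j,s,\sigma}(u^{(\ell)})$. Thus every symbol of the register stands for a linear function of $u$. For each set of at most three of these symbols we impose the constraint that the corresponding linear functions take the assigned values at some common point of $\F^L$.
\end{Def}
By \eqref{param} and Lemma \ref{length}, the number of symbols and their domain sizes are $(L/\delta)^{O(1)}$. The constraints can be checked by Gaussian elimination. Every $u \in \{0,1\}^L$ determines values for the other symbols that satisfy them.

\subsection{The error bound}

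A \textit{word} is a binary string of length at most $L$. For a word $a$ of length $\ell$, define
$$ H_\sigma(a) \ \doteq \ \big[\, h_\sigma(u^{(\ell)}) = h_\sigma(a,0,\ldots,0) \,\big], \qquad H(a) \ \doteq \ q^{-T}\sum_{\sigma \in \F^T} H_\sigma(a). $$
Each $H_\sigma(a)$ is a function of one symbol, and $H(a)$ is our substitute for the event that $u$ begins with $a$. For the empty word, $H_\sigma = 1$. If $\ell < L$ and $\beta \in \{0,1\}$, linearity of $h_\sigma$ gives the following identity on three symbols:
\begin{align}
& H_\sigma(a\beta)\,[u_{\ell+1} = \beta] \ = \ H_\sigma(a)\,[u_{\ell+1} = \beta]. \label{extend}
\end{align}

\begin{lemma}\label{test} Let $\mu$ be a local measure of order at least $3$ on a system containing the register $u$. For every word $a$ of length $\ell$ and every $1 \le j \le \ell$,
$$ \mu\big(H(a)\,[u_j \ne a_j]\big) \ \le \ \delta\, \mu\big([u_j \ne a_j]\big). $$
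\end{lemma}
\noindent {\em Proof.} Write $z = u^{(\ell)} - (a,0,\ldots,0)$. By linearity, $h_\sigma(z)$ and $M_{j,s,\sigma}(z)$ are each functions of one symbol. By Definition \ref{reg}, as long as at most three symbols are involved we may argue as if $z$ were an actual vector in $\F^L$.

For $s \in \{0,1\}^t$ and $\sigma \in \F^t$, let $G_{s,\sigma}$ be the indicator of the following condition: $z_j \ne 0$ and, for each $r \le t$, $f_r \neq 0$ if and only if $s_r = 1$. This is a function of $M_{j,s,\sigma}(z)$. For $t = 0$ it equals $[u_j \ne a_j]$. For $t<T$ and $\tau \in \F$ we have two identities, each on two symbols:
\begin{align}
& G_{s0,\sigma\tau} = G_{s,\sigma}\,[B_{t+1}(\tau) = 0], \qquad G_{s1,\sigma\tau} = G_{s,\sigma}\,[B_{t+1}(\tau) \ne 0]. \label{split}
\end{align}
Their right-hand sides, for all $\tau$, are functions of $M_{j,s,\sigma}(z)$ alone.

If $G_{s,\sigma} = 1$, the pointer is at a nonzero entry. Hence $B_{t+1}$ is a nonzero polynomial of degree less than $T$, and it vanishes at fewer than $T \le q/T$ values of $\tau$. Put $g(s) \doteq q^{-t}\sum_{\sigma \in \F^t}\mu(G_{s,\sigma})$. Averaging \eqref{split} over $\tau$ and $\sigma$ yields $g(s0) \le g(s)/T$ and $g(s1) \le g(s)$. Consequently
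\begin{align}
& g(s) \ \le \ T^{-d}\,\mu([u_j \ne a_j]) \qquad \text{whenever $s$ has at least $d$ zeros.} \label{zeros}
\end{align}

Now fix $\sigma \in \F^T$. Multiplied by $H_\sigma(a)$, the identities \eqref{split} involve three symbols. Applying them for $t = 0,\ldots,T-1$ gives
$$ \mu\big(H_\sigma(a)\,[u_j \ne a_j]\big) \ = \ \sum_{s \in \{0,1\}^T}\mu\big(H_\sigma(a)\,G_{s,\sigma}\big). $$
Suppose $s$ has at least $d$ ones, the $d^{th}$ of them at step $r$. Then $f_r$ is an entry of $Z_{r,d}$, and so of $h_\sigma(z)$. Since $G_{s,\sigma} = 1$ forces $f_r \ne 0$, we get $H_\sigma(a)G_{s,\sigma} = 0$. Every other $s$ has more than $d$ zeros, and we bound its term by $\mu(G_{s,\sigma})$. Average over $\sigma$ and use \eqref{zeros}. The left-hand side of the lemma is then at most $2^T T^{-d}\mu([u_j \ne a_j])$, and \eqref{param} completes the proof. \QED\\

A set $\cP$ of words is a \textit{partition} if every word of length $L$ has exactly one prefix in $\cP$.

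\begin{lemma}\label{part} For a local measure $\mu$ of order at least $3$ and a partition $\cP$,
$$ \mu(1) \ \le \ \sum_{a \in \cP}\mu(H(a)) \ \le \ (1+\delta|\cP|)\,\mu(1). $$
\end{lemma}
\noindent {\em Proof.} Let $a$ have length $\ell<L$. By \eqref{extend},
$$ \mu(H(a0)) + \mu(H(a1)) - \mu(H(a)) \ = \ \sum_{\beta \in \{0,1\}}\mu\big(H(a\beta)\,[u_{\ell+1} \ne \beta]\big). $$
By Lemma \ref{test} this lies between $0$ and $\delta\mu(1)$. Finally, $\cP$ arises from the empty word by $|\cP|-1$ replacements of a word $a$ by $a0$ and $a1$. \QED

\section{Covering sets}\label{seccov}

In this section we prove Theorem \ref{pitch}. For set covering, \cite{BZ18} increases the pitch by one by branching on each row, since some variable in that row must equal $1$. A knapsack row \eqref{knap} stands for exponentially many set covering rows, namely $\sum_{j\,:\,a_j=0}x_j \ge 1$ for each binary $a \notin \Pi$. We construct an operator of polynomial size that has the effect of branching on all of them.

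Order the variables so that $w_1 \ge \cdots \ge w_n$, and consider the first index $i$ at which $x \in \Pi$ differs from $a$. If $x_i = 1$, we have found a variable to branch on. If $x_i = 0$, a small monotone formula will find one. The equality test locates $i$, and a counter ensures that such a variable is found even when the test errs.

\subsection{Monotone formulas}

The link between monotone formulas and extended formulations goes back to \cite{Hru} and was applied to knapsack sets in \cite{BFHS}. We use the construction of \cite{FHW}.

Let $Q \subseteq [0,1]^n$ be a nonempty polytope with an extended formulation of size $\mathop{\rm size}(Q) \ge n$. Define the cones
$$ \widehat Q \doteq \{(\lambda,\lambda x) \, : \, \lambda \ge 0,\ x \in Q\}, \qquad \widehat Q_j \doteq \{(\lambda,y) \in \widehat Q \, : \, y_j = \lambda\}. $$
To describe $\widehat Q$, multiply the right-hand sides of the formulation by $\lambda$ and add the bounds $0 \le y_j \le \lambda$. For a formula $\phi$ in $\wedge$ and $\vee$, obtain the cone $\phi(\widehat Q) \subseteq \widehat Q$ by replacing variable $j$ with $\widehat Q_j$, each $\wedge$ with intersection, and each $\vee$ with Minkowski sum. The constants true and false become $\widehat Q$ and $\{0\}$. This cone has a description of size $O(|\phi| \mathop{\rm size}(Q))$.

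\begin{lemma}\label{fhw} \cite{FHW} (a) If $x \in Q$ is binary and $\phi(x)$ is true, then $(1,x) \in \phi(\widehat Q)$. (b) Let $\phi(a)$ be false, and let the linear function $g$ be nonnegative on $\widehat Q_j$ for every $j$ with $a_j = 0$. Then $g$ is nonnegative on $\phi(\widehat Q)$.
\end{lemma}
\noindent {\em Proof.} Both parts follow by induction on $\phi$. For (a), note that every cone contains $0$. For (b), a false conjunction has a false term, and all terms of a false disjunction are false. \QED\\

We need two standard facts. In both, the formula can be constructed in polynomial time.
\begin{itemize}
\item[(f.1)] The condition $y_1+\cdots+y_N \ge k$ has a monotone formula of size $N^{O(1)}$. This follows from sorting networks of logarithmic depth \cite{AKS}.
\item[(f.2)] For integers $v_j$ and $\theta$ with at most $L$ bits, the condition $\sum_{j \le N}v_jy_j \ge \theta$ has a formula of size $(NL)^{O(1)}$ in $\wedge$, $\vee$ and possibly negated variables. This follows from circuits of logarithmic depth for iterated addition and comparison \cite[Chapter 3]{Weg}.
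\end{itemize}

\begin{lemma}\label{formulas} For $1 \le i \le n+1$ and $0 \le k \le n$, one can construct in polynomial time a monotone formula $\phi_{i,k}$ of size $n^{O(1)}$ that is
\begin{itemize}
\item[(a)] true at every $x \in \Pi$ with $x_i = 0$ and $\sum_{j<i}x_j = k$, and
\item[(b)] false at every binary $a \notin \Pi$ with $a_i = 1$ and $\sum_{j<i}a_j \le k$.
\end{itemize}
For $i = n+1$ the conditions on $x_i$ and $a_i$ are omitted.
\end{lemma}
\noindent {\em Proof.} We use Berkowitz's device for removing negations \cite{Ber}. Given $\theta$, take the formula (f.2) for $\sum_{j<i}w_jy_j \ge \lceil\theta\rceil$. Replace each negated variable $\neg y_l$ by the formula (f.1) for $\sum_{j<i,\, j \ne l}y_j \ge k$, and then take the conjunction with $\sum_{j<i}y_j \ge k$. The resulting monotone formula $\chi_\theta$ is false if $\sum_{j<i}y_j<k$. If $\sum_{j<i}y_j = k$, it is equivalent to $\sum_{j<i}w_jy_j \ge \theta$. So we may take $\phi_{n+1,k} = \chi_{w_0}$.

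For $i \le n$ and $j>i$, let $\bar w_j = \lfloor nw_j/w_i\rfloor \le n$, and set
$$ \phi_{i,k}(y) \ \doteq \ \bigvee_{t=0}^{n^2}\Big(\Big[\sum_{j>i}\bar w_jy_j \ge t\Big] \ \wedge \ \chi_{\,w_0-w_i-tw_i/n}(y)\Big). $$
The bracket is expressed by (f.1) with repeated variables. By Remark \ref{FT}, the size is $n^{O(1)}$.

For $x$ as in (a), let $t = \sum_{j>i}\bar w_jx_j$. Then $\sum_{j>i}w_jx_j \le tw_i/n+w_i$. As $x \in \Pi$ and $x_i = 0$, term $t$ is true. For $a$ as in (b), if term $t$ were true we would have $\sum_{j<i} a_j = k$ and
$$ w^Ta \ \ge \ (w_0-w_i-tw_i/n)+w_i+tw_i/n \ = \ w_0, $$
a contradiction. \QED

\subsection{The formulation}

Given $Q$ and the row \eqref{knap}, we define a set $\Psi(Q) \subseteq Q$ in two steps.
\begin{itemize}
\item[{\bf (I)}] Form a system with one register $(X_1,\ldots,X_n)$, using $L = n$ and $\delta = 1/n$. Add counters $\kappa_0,\ldots,\kappa_n$ with domain $\{0,\ldots,n\}$ and the constraints $\kappa_0 = 0$, $\kappa_i = \kappa_{i-1}+X_i$.
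\item[{\bf (II)}] For $|U| \le 8$ and $\xi \in \Omega(U)$, introduce a vector of variables $Y(U,\xi) \in \widehat Q$. Impose \eqref{marg} on these vectors, set the vector for $U = \emptyset$ equal to $(1,x)$, and require
\begin{subequations}
\begin{align}
& Y(U,\xi) \in \widehat Q_i && \text{if $\xi$ sets } X_i = 1, \label{c1}\\
& Y(U,\xi) \in \phi_{i,k}(\widehat Q) && \text{if $\xi$ sets } X_i = 0 \text{ and } \kappa_{i-1} = k, \label{c2}\\
& Y(U,\xi) \in \phi_{n+1,k}(\widehat Q) && \text{if $\xi$ sets } \kappa_n = k. \label{c3}
\end{align}
\end{subequations}
\end{itemize}
Let $\Psi(Q)$ be the projection to $x$-space. This description has size $n^{O(1)}\mathop{\rm size}(Q)$.

\begin{lemma}\label{psivalid} $Q \cap \Pi \subseteq \Psi(Q)$.
\end{lemma}
\noindent {\em Proof.} A point $x \in Q \cap \Pi$ determines a value for every symbol. Put $Y(U,\xi) = (1,x)$ if $\xi$ agrees with these values, and $Y(U,\xi) = 0$ otherwise. Now apply Lemmas \ref{fhw}(a) and \ref{formulas}(a). \QED

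\begin{lemma}\label{branch} Let $a \notin \Pi$ be binary, and let the linear function $g$ be nonnegative on $\widehat Q_j$ for every $j$ with $a_j = 0$. Then $g(1,x) \ge 0$ for all $x \in \Psi(Q)$.
\end{lemma}
\noindent {\em Proof.} The numbers $\nu(U,\xi) \doteq g(Y(U,\xi))$ form a signed local measure of order $8$, and we must show that $\nu(1) \ge 0$. Write
$$ k_i = \sum_{j \le i}a_j, \qquad D_i = [X_i \ne a_i], \qquad E_i = [\kappa_i = k_i], \qquad H_i = H(a_1\ldots a_i). $$

We claim that if $W$ is one of the functions $D_iE_{i-1}$, $D_iE_i$ or $E_n$, then $\nu(W\,\cdot)$ is a (nonnegative) local measure of order $5$. In the first two cases, let $U$ contain $X_i,\kappa_{i-1},\kappa_i$, and let $\xi \in \Omega(U)$ have $W(\xi) = 1$. If $a_i = 0$, then $\xi$ sets $X_i = 1$, and $\nu(U,\xi) \ge 0$ by \eqref{c1}. If $a_i = 1$, then $\xi$ sets $X_i = 0$ and $\kappa_{i-1} = \kappa_i = k$, where $k \in \{k_{i-1},k_i\}$. By Lemma \ref{formulas}(b), $\phi_{i,k}(a)$ is false, so $\nu(U,\xi) \ge 0$ by \eqref{c2} and Lemma \ref{fhw}(b). The case $W = E_n$ follows in the same way from \eqref{c3}. This proves the claim.

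By \eqref{extend} and the counter constraint,
$$ (1-D_i)E_{i-1}H_{i-1} \ = \ (1-D_i)E_iH_i, $$
and for each seed this is an identity on five symbols. Also $E_0H_0 = 1$. Let $f \ge 0$ be any function of two symbols. Telescoping gives
$$ \nu(f) \ = \ \nu(fE_nH_n) + \sum_{i=1}^n\nu(fD_iE_{i-1}H_{i-1}) - \sum_{i=1}^n\nu(fD_iE_iH_i). $$
By the claim, the first term and the first sum are nonnegative. Put $W_i = D_iE_i$. Lemma \ref{test}, applied to the local measure $\nu(fW_i\,\cdot)$ of order $3$, gives $\nu(fW_iH_i) \le \frac1n\nu(fW_i)$. Therefore
$$ \nu(f) + \frac1n\sum_{i=1}^n\nu(fW_i) \ \ge \ 0. $$
To remove the error term, take $f = 1-W_l$ and sum over $1 \le l \le n$. The terms $\nu(W_i)$ cancel, leaving
$$ n\,\nu(1) \ \ge \ \frac1n\sum_{i,l}\nu(W_iW_l). $$
The right-hand side is nonnegative by the claim. \QED\\

\noindent {\em Proof of Theorem \ref{pitch}.} Let $\Psi_r$ be the operator for row $r$ of $Ax \ge b$, built with that row's own ordering of the variables. Set
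$$ Q^0 = [0,1]^n, \qquad Q^\pi = \bigcap_{r=1}^m\Psi_r(Q^{\pi-1}). $$
By Lemma \ref{psivalid}, every $Q^\pi$ contains $\Sigma(A,b)$. Each level multiplies the size by at most $m\,n^{O(1)}$, which gives the bounds on size and time.

We show by induction that $Q^\pi$ satisfies each valid inequality $\alpha^Tx \ge \alpha_0$ of pitch $\le \pi$. This is clear if $\alpha_0 \le 0$, which covers $\pi = 0$. Otherwise, let $a$ be the indicator vector of the complement of $S(\alpha)$. Since $\alpha^Ta = 0<\alpha_0$, the point $a$ violates some row $r$. For $j \in S(\alpha)$, the inequality
$$ \sum_{l \ne j}\alpha_lx_l \ \ge \ \alpha_0-\alpha_j $$
is valid and has pitch $\le \pi-1$, so it holds on $Q^{\pi-1}$. Hence $g(\lambda,y) = \alpha^Ty-\alpha_0\lambda$ satisfies the hypothesis of Lemma \ref{branch} for $Q = Q^{\pi-1}$ and row $r$. It follows that $\alpha^Tx \ge \alpha_0$ holds on $\Psi_r(Q^{\pi-1}) \supseteq Q^\pi$. \QED

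\section{Minimum-knapsack}\label{secknap}

In this section we prove Theorem \ref{main}. Section \ref{seccov} is not needed.

\subsection{Motivation}

The dynamic program whose state is the weight collected so far gives an exact formulation of $\Pi$, but it has exponentially many states. On the other hand, when the costs are small integers, the optimal cost-to-go is a step function of the state with few steps. This is the fact behind the approximation scheme of \cite{IK}. The steps depend on the costs, so the formulation cannot know where they are.

We store each state in a register and regard a word $a$ as the interval $I(a)$ of those integers in $[0,2^L)$ whose $L$-bit expansion begins with $a$. Testing prefixes in this way is how randomized protocols compare two numbers \cite{Nis}. The quantity $\mu(H(a))$ then estimates the probability of $I(a)$, and a single linear program provides these estimates for all words $a$.

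\begin{example} Let $L = 4$, and suppose the cost-to-go is $1$ on $\{0,\ldots,4\}$ and $0$ on $\{5,\ldots,15\}$. It is constant on each interval of the partition $\{00,\,0100,\,0101,\,011,\,1\}$. Our estimate of its expectation is $\mu(H(00))+\mu(H(0100))$.
\end{example}

\subsection{The formulation}

By Remark \ref{FT}, we can choose $L = O(n^3)$ with $\sum_{j=1}^n w_j<2^{L-1}$. Put $\rho = 2^{L-1}-w_0$. A binary vector $x$ lies in $\Pi$ exactly when the $L$-bit number $\rho+w^Tx$ has leading bit $1$. Let $w_{i,j}$ be bit $j$ of $w_i$, counting from the most significant. Fix
\begin{align}
& p = \lceil 2n/\epsilon\rceil, \qquad K = np, \qquad N = 3KL, \qquad \delta = \frac{1}{6nN^3}. \label{choice}
\end{align}
\begin{itemize}
\item[{\bf (I)}] Form a system with binary symbols $X_1,\ldots,X_n$, registers $u^0,\ldots,u^n$ with parameters $L$ and $\delta$, and binary carry symbols $\gamma^i_0,\ldots,\gamma^i_L$ for $1 \le i \le n$. Add the constraints
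\begin{subequations}
\begin{align}
& u^0_j = \text{bit $j$ of } \rho \quad (1 \le j \le L), \qquad u^n_1 = 1, \label{ends}\\
& \gamma^i_0 = 0, \qquad \gamma^i_L = 0 \quad (1 \le i \le n), \label{carry}\\
& u^{i-1}_j+w_{i,j}X_i+\gamma^i_j \ = \ u^i_j+2\gamma^i_{j-1} \quad (1 \le i \le n,\ 1 \le j \le L). \label{add}
\end{align}
\end{subequations}
Each equation is a separate constraint over the integers. Together, \eqref{carry} and \eqref{add} say that $u^i = u^{i-1}+w_iX_i$ as binary numbers.
\item[{\bf (II)}] The formulation states that $\mu$ is a local measure of order $7$ for this system, that $\mu(1) = 1$, and that $x_i = \mu(X_i)$ for $1 \le i \le n$.
\end{itemize}
Let $Q$ be the projection to $x$-space.

\begin{lemma}\label{valid} We have $\Pi \subseteq Q \subseteq [0,1]^n$. The formulation has size $(n/\epsilon)^{O(1)}$ and can be constructed in time polynomial in the input length and $1/\epsilon$.
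\end{lemma}
\noindent {\em Proof.} A point of $\Pi$ determines values for all symbols that satisfy all constraints, and the marginals of this single assignment are feasible. Clearly $0 \le \mu(X_i) \le 1$. The number of symbols and their domain sizes are polynomial in $n$, $L$ and $1/\delta$, and the order is constant. \QED

\subsection{The approximation guarantee}

Fix a feasible solution $(x,\mu)$, and write $H^i$ for the test on register $u^i$. For words $a,a'$ and $\beta \in \{0,1\}$, define
$$ F_i(a,a',\beta) \ \doteq \ \mu\big(H^{i-1}(a)\,H^i(a')\,[X_i = \beta]\big) \ \ge \ 0. $$
One may think of this as the flow from $I(a)$ to $I(a')$ at stage $i$ of the dynamic program. Call the triple $(a,a',\beta)$ \textit{compatible} at stage $i$ if some $r \in I(a)$ has $r+\beta w_i \in I(a')$.

\begin{lemma}\label{leak} If $(a,a',\beta)$ is not compatible at stage $i$, then $F_i(a,a',\beta) \le 2L\delta$.
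\end{lemma}
\noindent {\em Proof.} Let $a$ and $a'$ have lengths $\ell$ and $\ell'$. Fix seeds $\sigma,\sigma'$, and consider the local measure of order $4$
$$ \nu \ = \ \mu\big(H^{i-1}_\sigma(a)\,H^i_{\sigma'}(a')\,[X_i = \beta]\ \cdot\,\big). $$
We claim that
\begin{align}
& \nu(1) \ \le \ \sum_{j=1}^{\ell}\nu\big([u^{i-1}_j \ne a_j]\big)+\sum_{j=1}^{\ell'}\nu\big([u^i_j \ne a'_j]\big). \label{union}
\end{align}
We may assume $\nu(1)>0$. For each $j$, the measure $\nu/\nu(1)$ gives a probability distribution on the quadruple $(\gamma^i_{j-1},u^{i-1}_j,u^i_j,\gamma^i_j)$. It is supported on solutions of \eqref{carry} and \eqref{add} with $X_i = \beta$. Consecutive quadruples share one carry symbol, on which their distributions agree.

Draw the first quadruple, and then draw each subsequent one conditionally on the shared carry. This produces a true joint distribution with the given marginals, under which $u^i = u^{i-1}+\beta w_i$ always holds. By incompatibility, in every outcome $u^{i-1}$ does not begin with $a$, or $u^i$ does not begin with $a'$. The union bound gives \eqref{union}.

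Now average \eqref{union} over $\sigma$ and $\sigma'$. The left-hand side becomes $F_i(a,a',\beta)$. For fixed $\sigma'$, the local measure $\mu(H^i_{\sigma'}(a')[X_i = \beta]\,\cdot)$ has order $5$ and total mass at most $1$. So, by Lemma \ref{test}, each term of the first sum averages to at most $\delta$. The second sum is treated symmetrically. \QED

\begin{lemma}\label{integer} If $c \in \Z^n$ and $\|c\|_1 \le K$, then $c^Tx \ge \OPT(c)-1$.
\end{lemma}
\noindent {\em Proof.} Define functions on the nonnegative integers by
$$ V_n(r) = K\,[r<2^{L-1}], \qquad V_{i-1}(r) = \min\{V_i(r),\ c_i+V_i(r+w_i)\}. $$
Then $V_0(\rho)$ is the minimum of $c^Ty+K[y \notin \Pi]$ over binary $y$. The costs of two binary vectors differ by at most $K$, so $V_0(\rho) = \OPT(c)$.

Each $V_i$ is nonincreasing and integer-valued, with $|V_i| \le K$. Hence it has at most $2K$ jumps. Starting from the empty word, split a word $a$ into $a0$ and $a1$ whenever $V_i$ is not constant on $I(a)$. Each jump accounts for at most $L$ splits. We obtain a partition $\cP_i$ with at most $2KL+1 \le N$ words, such that $V_i$ takes a single value $V_i(a)$ on $I(a)$ for each $a \in \cP_i$. Put
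$$ \Phi_i \ \doteq \ \sum_{a \in \cP_i}V_i(a)\,\mu(H^i(a)). $$

We first bound $\Phi_n$ and $\Phi_0$. Since $\cP_n = \{0,1\}$ and $u^n_1 = 1$, Lemma \ref{test} gives $\Phi_n \le K\delta$. All bits of $u^0$ are fixed by \eqref{ends}. Thus $\mu(H^0(a)) = 1$ for the word $a \in \cP_0$ with $\rho \in I(a)$, by \eqref{extend}. For the other words of $\cP_0$, Lemma \ref{test} gives $\mu(H^0(a)) \le \delta$. Therefore
\begin{align}
& \Phi_0-\Phi_n \ \ge \ \OPT(c)-KN\delta-K\delta \ \ge \ \OPT(c)-N^3\delta. \label{boundary}
\end{align}

Next fix $1 \le i \le n$. In the sums below, $a \in \cP_{i-1}$, $a' \in \cP_i$ and $\beta \in \{0,1\}$. Apply Lemma \ref{part} to one of the two registers, after using (m.2) to absorb $[X_i = \beta]$ and the test on the other register, one seed at a time. For the third line below, apply it to both registers in turn. As $N\delta \le 1$, we get
\begin{align*}
& \mu(H^{i-1}(a)) \ \le \ \sum_{a',\beta}F_i(a,a',\beta) \ \le \ (1+N\delta)\,\mu(H^{i-1}(a)),\\
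& \mu(H^i(a')) \ \le \ \sum_{a,\beta}F_i(a,a',\beta) \ \le \ (1+N\delta)\,\mu(H^i(a')),\\
& x_i \ \le \ \sum_{a,a'}F_i(a,a',1) \ \le \ (1+N\delta)^2x_i \ \le \ x_i+3N\delta.
\end{align*}
Lemma \ref{part} also shows that $\sum_a\mu(H^{i-1}(a))$ and $\sum_{a'}\mu(H^i(a'))$ are at most $2$. Consequently the quantity
$$ \Delta_i \ \doteq \ \sum_{a,a',\beta}F_i(a,a',\beta)\,\big(\beta c_i+V_i(a')-V_{i-1}(a)\big) $$
differs from $c_ix_i+\Phi_i-\Phi_{i-1}$ by at most $(3+2+2)KN\delta \le N^3\delta$.

For a compatible triple, the factor in parentheses is nonnegative by the definition of $V_{i-1}$. For the remaining triples, at most $2N^2$ in number, it is at least $-3K$, and Lemma \ref{leak} applies. Hence $\Delta_i \ge -12KLN^2\delta = -4N^3\delta$, and so
$$ c_ix_i+\Phi_i-\Phi_{i-1} \ \ge \ -5N^3\delta. $$
Summing over $i$ and using \eqref{boundary} and \eqref{choice}, we conclude that
$$ c^Tx \ \ge \ \OPT(c)-6nN^3\delta \ = \ \OPT(c)-1. \QED $$

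\noindent {\em Proof of Theorem \ref{main}.} By Lemma \ref{valid}, only the final inequality remains to be proved. By scaling, assume $\|c\|_\infty = 1$, and let $c'_j = \lfloor pc_j\rfloor$. Then $\|c'\|_1 \le K$. For $x \in Q$, Lemma \ref{integer} gives
$$ p\,c^Tx \ \ge \ c'^{\,T}x \ \ge \ \OPT(c')-1 \ \ge \ p\OPT(c)-n-1. $$
Since $(n+1)/p \le \epsilon$, the theorem follows. \QED\\

\noindent {\em Proof of Corollary \ref{cor}.} (a) Use Theorem \ref{main} with $\epsilon/2$. Given $c \ge 0$, let $c'_j = \min\{c_j,\OPT(c)\}$. Each point of $\Pi$ either uses an item whose cost was reduced, or has unchanged cost. Hence $\OPT(c') = \OPT(c)$. For $x \in Q$,
$$ c^Tx \ \ge \ c'^{\,T}x \ \ge \ (1-\epsilon/2)\OPT(c) \ \ge \ \OPT(c)/(1+\epsilon). $$

(b) Fix at $0$ every item that does not fit in the knapsack by itself. Then, for $c \ge 0$ on the remaining items, the integer optimum is at least $\|c\|_\infty$. Complement the variables and apply Theorem \ref{main}. The maximum over the resulting relaxation exceeds the integer optimum by at most $\epsilon\|c\|_\infty$.

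(c) Use Theorem \ref{main} with $\epsilon/p$. \QED

\end{document}
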